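\documentclass[11pt]{amsart}
\usepackage{fullpage,amssymb,mathrsfs}

\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\scri}{\mathscr I}
\newcommand{\bR}{\mathbb R}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Dir}{\mathsf D}
\newcommand{\p}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

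\title[Global solutions of the IBVP and cosmic censorship]{Global solutions of the initial boundary value problem for the vacuum Einstein equations and failure of strong cosmic censorship}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the long-time behavior of the vacuum Einstein equations in $3+1$ dimensions, on a compact ball whose timelike boundary is required to be umbilic. We prove that the maximally symmetric solutions are globally nonlinearly stable, for each sign of the cosmological constant $\Lambda$ and with no symmetry assumption on the perturbation. For $\Lambda\geq0$ the perturbed spacetimes are complete and have a smooth conformal infinity. For $\Lambda<0$ the boundary exists for infinite proper time, yet the maximal development extends across a Cauchy horizon as a $C^\infty$ vacuum solution. Strong cosmic censorship therefore fails on an open set of data. This failure is already forced by the data on one patch at the boundary, whatever the data are elsewhere.
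\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a compact 3-manifold with boundary $\Sigma$. The initial boundary value problem (IBVP) for the vacuum Einstein equations asks for an Einstein metric $g$ on the product of $S$ with an interval, such that $S$ is spacelike, the cylinder $\cC$ over $\Sigma$ is timelike, and given initial and boundary conditions hold. This paper is about the behavior of such solutions for all time.

The theory of the Cauchy problem has three stages: local well-posedness \cite{CB}, the maximal development \cite{CBG}, and the global properties of that development. The main questions at the third stage are the stability of the maximally symmetric solutions and strong cosmic censorship. The latter asserts that the maximal development of generic data cannot be extended.

Work on the IBVP has concentrated on the first two stages. Local well-posedness with gauge-dependent boundary data was proved by Friedrich--Nagy \cite{FN} and Kreiss--Reula--Sarbach--Winicour \cite{KRSW}, and Friedrich \cite{F09} isolated the problem of geometric uniqueness. An and Anderson \cite{AA} obtained geometric uniqueness and a maximal development by posing the boundary conditions in a gauge determined by the metric. As they explain, their development may end merely because this gauge degenerates. The global questions are thus best asked for \emph{geometric} boundary conditions, which involve only the induced metric $g_\cC$ and the second fundamental form $K_\cC$. Among these, Dirichlet data are treated under a convexity assumption in \cite{AA1}, and conformal--mean curvature data are ill-posed at the linear level \cite{LRSW}. Fournodavlos and Smulevici \cite{FS1,FS2} proved local existence and geometric uniqueness when $\cC$ is totally geodesic or umbilic.

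We answer both global questions, near the maximally symmetric solutions, for the umbilic problem
\begin{equation}\label{ibvp}
\Ric_g=\Lambda g,\qquad K_\cC=\lambda\, g_\cC\ \text{ on }\cC .
\end{equation}
Here $\Lambda,\lambda$ are constants and $K_\cC(u,v)=g(\nabla^g_u\nu,v)$, with $\nu$ the outward unit normal. Doubling a solution across $\cC$ gives a closed universe containing a thin wall of tension $\lambda/2\pi$ \cite{Vil,IS}.

\subsection{Global stability}
The initial data consist of the metric $\gamma$ and second fundamental form $\kappa$ of $S$, and the corner angle $\omega$ on $\Sigma$. The angle is defined by $\nu=\cosh\omega\,n+\sinh\omega\,T$, where $T$ is the future unit normal of $S$ and $n$ is the outward unit normal of $\Sigma$ in $S$.

\begin{Definition}\label{adm}
Smooth data $(\gamma,\kappa,\omega)$ are \emph{admissible} if they are induced by a smooth Lorentz metric which satisfies \eqref{ibvp} to infinite order along $S$. (These are the constraint equations and the corner conditions of all orders.) A \emph{development} of the data is a smooth solution of \eqref{ibvp} which induces them and is globally hyperbolic with timelike boundary \cite{AFS}, with Cauchy surface $S$. It is \emph{maximal} if it is not a proper open subset of another development.
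\end{Definition}

By local geometric uniqueness \cite{FS2} and the argument of \cite{CBG} (compare \cite[\S5.2]{AA}), the maximal development is unique and contains every development of the data or of a part of them. This gives our results their meaning, but it is not used in the proofs.

We now describe the maximally symmetric solutions. Take $\kappa=0$, $\omega=0$, and let $S$ be a geodesic ball of curvature $\Lambda/3$ whose boundary has principal curvatures $\lambda$. Scale so that $\Sigma$ is a unit sphere. The Gauss equation then gives
\begin{equation}\label{norm}
\Lambda=3(1-\lambda^2),\qquad \lambda>-1,
\end{equation}
which we assume from now on. Unless stated otherwise,
\[
S=\{x\in S^3\subset\bR^4:x^4\geq0\},\qquad M=[-4,4]\times S,\qquad \cC=[-4,4]\times\Sigma .
\]
Write $x^4=\cos\varrho$, so that $\varrho$ is the distance from the center of $S$. The \emph{model} is
\begin{equation}\label{model}
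g_0=\Omega^{-2}\bar g_0,\qquad \bar g_0=-dt^2+g_{S^3},\qquad \Omega=\cos t+\lambda x^4,
\end{equation}
on the component $\cP$ of $\{\Omega>0,\ |t|<4\}$ which contains $S=\{t=0\}$. It is a part of de Sitter, Minkowski or anti-de Sitter space, according as $\lambda<1$, $\lambda=1$ or $\lambda>1$. For $\lambda=1$ it is the inside of a one-sheeted hyperboloid. In each case the boundary is a unit de Sitter space of dimension three. Denote the model data by $(\gamma_0,0,0)$.

\begin{Theorem}[Global stability]\label{stab}
For each $\lambda>-1$ there are $\epsilon_0,C>0$ such that all admissible data with
\[
\epsilon:=\|(\gamma-\gamma_0,\kappa,\omega)\|_{C^8}\leq\epsilon_0
\]
have a maximal development $(\cD,g)$, $\cD\subset\cP$, with the following properties.
\begin{enumerate}
\item $g=\Omega^{-2}\bar g$, where $\bar g$ is a smooth Lorentz metric on all of $M$ which depends continuously on the data in the $C^\infty$ topology. Moreover
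\[
\|\bar g-\bar g_0\|_{C^1(M)}\leq C\epsilon,\qquad |W_g|\leq C\epsilon\,\Omega^3 .
\]
\item The boundary of $\cD$ is $(-\frac\pi2,\frac\pi2)\times\Sigma$, and it is causally geodesically complete. If $\tau$ is proper time along the $t$-lines, then $|\Ric_{g_\cC}-2g_\cC|\leq C\epsilon\, e^{-3|\tau|}$.
\item If $\Lambda\geq0$, then $\cD=\cP$. Every inextendible causal geodesic is complete unless it ends on the boundary, and $(\cD,g)$ has no proper extension.
\end{enumerate}
\end{Theorem}

Here $W_g$ is the Weyl tensor, and tensors are measured in $g$-orthonormal frames whose timelike vector is parallel to $\p_t$. In an extension, $\cC$ is required to remain part of the boundary. When $\Lambda=0$, statement (1) provides a smooth null infinity with regular points at future and past timelike infinity. The theorem applies to an infinite-dimensional family of data with $W_g\neq0$, see Proposition \ref{data}.

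\subsection{Strong cosmic censorship}
For $\Lambda<0$ the maximal development of the model is $\{|t|+\varrho<\pi\}$. Its future Cauchy horizon issues from the sphere $\Sigma_\infty=\{\frac\pi2\}\times\Sigma$, which the boundary reaches only after infinite proper time. An observer who crosses the horizon sees the whole infinite history of a boundary point, with unbounded blueshift. This is the situation in which Penrose's argument \cite{Pen} predicts that perturbations make the horizon singular. The prediction fails.

\begin{Theorem}[A stable Cauchy horizon]\label{scc}
Let $\Lambda<0$. For all data as in Theorem \ref{stab}, the maximal development $\cD$ is a proper subset of $\cP$, and $g$ is a $C^\infty$ solution of \eqref{ibvp} on all of $\cP$. The development is timelike geodesically incomplete. Every incomplete causal geodesic which does not end on the boundary continues across the Cauchy horizon into $\cP\setminus\cD$.
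\end{Theorem}

Thus strong cosmic censorship is false for \eqref{ibvp}, even in its weakest form, which only excludes smooth vacuum extensions. The Cauchy surface is compact, the boundary is complete, and the doubled wall satisfies the dominant energy condition.

The phenomenon is not confined to small data. Fix $y\in\Sigma$, let $d_y$ denote distance from $y$ in $S^3$, and put $S_*=\{t=1,\ d_y\leq1\}\subset M$. Admissible data on $S_*$ are defined as before, with corner $S_*\cap\cC$.

\begin{Theorem}[One patch suffices]\label{patch}
Let $\Lambda<0$. Admissible data on $S_*$ which are sufficiently $C^8$-close to those induced by $g_0$ have a future development $\cD_*$ with the following property. Every globally hyperbolic solution of \eqref{ibvp} which contains $\cD_*$ has a proper smooth vacuum extension.
\end{Theorem}

So if a data set of any size or topology contains one such patch, its maximal development is extendible. The hypothesis is open. We show in \S6.2 that it holds at late times for Schwarzschild--anti-de Sitter black holes of any mass inside an expanding umbilic boundary.

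\subsection{Further remarks}
We know of no earlier global stability theorem in $3+1$ dimensions, without symmetry, for a geometric condition at a finite boundary. The exception is the totally geodesic case, which reflection reduces to the Cauchy problem; thus Theorem \ref{stab} for $\lambda=0$ is essentially contained in \cite{F86}. For other recent work on these boundary conditions see \cite{Su,AAG}.

We also know of no earlier open set of vacuum data whose developments have a $C^\infty$ Cauchy horizon. The Kerr Cauchy horizon is stable in $C^0$ \cite{DL}, but is expected to be singular in stronger senses. For the BTZ black hole, any finite differentiability can persist at the linear level \cite{DRS}. Cauchy horizons in symmetric domain wall spacetimes appear in \cite{CGS}, and \cite{WL} argues that such horizons are unstable to matter perturbations. The collapse of perturbed anti-de Sitter bubbles is discussed in \cite{AC}.

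The limits of the results should be kept in mind. The condition \eqref{ibvp} contains no free functions, and we say nothing about general boundary data. The counterexample needs both $\Lambda<0$ and the boundary, so it does not bear on the conjecture for vacuum data without boundary. For the doubled spacetime, stability is proved only under perturbations which respect the reflection.

The strategy is Friedrich's \cite{F86}: after a conformal rescaling, a global problem becomes a problem on a finite time interval. From \cite{F95} we take the use of a gauge in which the conformal factor is known in advance, and of a reflecting condition on the rescaled Weyl tensor. We write the equations for a tractor connection \cite{BEG}, in the style of MacDowell--Mansouri \cite{MM}. An Einstein metric then corresponds to a parallel tractor, and an umbilic hypersurface to a parallel normal tractor \cite{BEG}. A local IBVP for the conformal equations at a finite boundary ruled by conformal geodesics was recently studied by Stevens and Valiente Kroon \cite{SVK}.

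The new point is that the boundary must be followed \emph{through} conformal infinity, where the physical equations make no sense. There is one obstacle. The reflecting condition conserves energy only if the frame is adapted to the boundary, and this adaptation is itself a consequence of the equations. We enlarge the Bianchi system so that $\cC$ is non-characteristic, using the classical device of dropping the symmetry in one spinor index (cf.\ \cite{Ill}). We can then run an iteration in which every iterate has an exactly umbilic boundary.

In \S2 we set up the conformal system and its gauge reduction. The linear estimates are proved in \S3. In \S4 we solve the reduced system and propagate the constraints. Theorems \ref{stab}--\ref{patch} are proved in \S5. The Appendix, \S6, constructs examples.

\section{The conformal system for a connection and a Weyl field}

\subsection{The system for $(A,\psi)$}
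Let $V=\bR^6$, with inner product of signature $(-,-,+,+,+,+)$. Identify $\Lambda^2V$ with $\mathfrak{so}(V)$ by $(u\wedge v)w=\la v,w\ra u-\la u,w\ra v$. On $M$ define
\[
Z=(\cos t,\sin t,x),\quad Y=\tfrac12(-\cos t,-\sin t,x),\quad
I=(-1,0,0,0,0,\lambda),\quad N=(0,0,0,0,0,1).
\]
Then $Z$ and $Y$ are null, and
\[
\la Z,Y\ra=1,\qquad \la I,Z\ra=\Omega,\qquad \la I,I\ra=-\Lambda/3,\qquad \la I,N\ra=\lambda .
\]
The map $dZ$ is an isometry from $(TM,\bar g_0)$ onto the bundle $E=\{Z,Y\}^\perp$. Let $e_a$ be a local orthonormal frame of $E$ with $e_0=\p_tZ$. Along $\cC$ the vector $N$ lies in $E$ and is the inward normal.

The first unknown is a 1-form $A$ with values in $\{a\in\mathfrak{so}(V):aI=0\}$. Put $D=d+A$, so that $DI=0$, and let $F$ be the curvature of $D$. For sections $v$ of $E$ write
\begin{equation}\label{split}
DZ=\theta+fZ,\qquad Dv=\nabla v-\la\theta,v\ra Y\mod Z .
\end{equation}
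This defines an $E$-valued 1-form $\theta=\theta^ae_a$, a 1-form $f$, and a metric connection $\nabla$ on $E$. We always assume that $|A|$ is small. Then $\theta$ is invertible, and $\bar g=\la\theta,\theta\ra$ is a Lorentz metric. We write $\nabla_a$ and $f_a$ for the components along $\theta^{-1}e_a$.

The second unknown is a tensor $\psi_{abcd}$ on $E$ with the algebraic symmetries of a Weyl tensor. Put
\[
\Psi=\tfrac14\psi_{abcd}\,\theta^a\wedge\theta^b\otimes e^c\wedge e^d,\qquad \cF(A,\psi)=\iota_I(Z\wedge\Psi).
\]
The $\mathfrak{so}(V)$-valued 2-form $\cF$ annihilates $I$ and $Z$. The \emph{conformal system} is
\begin{equation}\label{conf}
F=\cF(A,\psi)\ \text{ in }M,\qquad AN=0\ \text{ on }T\cC .
\end{equation}
It is regular where $\Omega=0$, and the model is the solution $(A,\psi)=(0,0)$. The boundary condition says that $DN=0$ along $\cC$. Since $\la Z,N\ra=0$ on $\cC$, it implies
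\begin{equation}\label{adapt}
\theta(T\cC)=E\cap N^\perp,\qquad \nabla N=0\ \text{ along }\cC .
\end{equation}

To relate \eqref{conf} to \eqref{ibvp}, let $g$ be any Lorentz metric. Form the bundle $\cT_g=\bR X\oplus TM\oplus\bR I$, in which $TM$ is orthogonal to $X$ and $I$, and $\la X,X\ra=0$, $\la X,I\ra=1$, $\la I,I\ra=-\Lambda/3$. It carries the metric connection
\begin{equation}\label{tractor}
DI=0,\qquad D_uX=u,\qquad D_uv=\nabla^g_uv-g(u,v)\big(I+\tfrac\Lambda3X\big).
\end{equation}
The curvature annihilates $X$ and $I$. On $TM$ it is the Riemann tensor minus the tensor of constant curvature $\Lambda/3$. Hence $\Ric_g=\Lambda g$ if and only if this curvature is a Weyl tensor. Also $K_\cC=\lambda g_\cC$ if and only if $\lambda X-\nu$ is parallel along $\cC$.

\begin{lemma}\label{metric}
If $(A,\psi)$ solves \eqref{conf}, then $g=\Omega^{-2}\bar g$ solves \eqref{ibvp} on $\{\Omega>0\}$. In the orthonormal frame $\Omega\,\theta^{-1}e_a$ its Weyl tensor is $\pm\Omega^3\psi$, the sign being a matter of convention.
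\end{lemma}

\begin{proof}
Put $X=Z/\Omega$. The bundle $\{X,I\}^\perp$ has the orthonormal frame $\hat e_a=e_a-\la I,e_a\ra X$, and $DX=\Omega^{-1}\theta^a\hat e_a$. So $DX$ identifies $(TM,g)$ with $\{X,I\}^\perp$. Since $D$ is metric and $DI=0$, it has the form \eqref{tractor} for some metric connection on $TM$. The torsion of that connection is $FX=0$, so it is $\nabla^g$. The identity
\begin{equation}\label{iota}
\iota_I(Z\wedge e_c\wedge e_d)=\Omega\,\hat e_c\wedge\hat e_d
\end{equation}
shows that $\cF$ is the Weyl-type tensor stated. Finally, along $\cC$ the vector $\lambda X-N$ lies in $\{X,I\}^\perp$ and is the outward unit normal $\nu$. Thus $\lambda X-\nu=N$ is parallel.
\end{proof}

\subsection{The Bianchi identities}
For an arbitrary pair $(A,\psi)$ put
\[
\nabla'=\nabla+3f,\qquad \cZ=F-\cF(A,\psi),\qquad \cB_{bcd}=\nabla'^a\psi_{abcd}.
\]
The symbol $O(\cdot)$ denotes a linear homogeneous expression in its arguments, with smooth coefficients which may depend on $(A,\psi)$.

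\begin{lemma}\label{bianchi}
One has $D\cZ=O(\cB,\cZ)$ and $\nabla^b\cB_{bcd}=O(\cB,\cZ)$. If $\cZ=0$, then $\cB=0$ wherever $\Omega\neq0$.
\end{lemma}

\begin{proof}
Differentiate $Z\wedge\Psi$ using \eqref{split}. The $\Lambda^3E$-component $\theta\wedge\Psi$ vanishes because $\psi$ is trace-free. The $Z\wedge Y\wedge E$-component vanishes by the cyclic identity for $\psi$. Hence
\[
D(Z\wedge\Psi)=Z\wedge\cY,\qquad \cY=d^\nabla\Psi+f\wedge\Psi .
\]
Let $\Theta=d^\nabla\theta-f\wedge\theta$. This is the $E$-component of $FZ=\cZ Z$. Then
\[
\cY=\cY_0+\tfrac12\psi_{abcd}\,\Theta^a\wedge\theta^b\otimes e^c\wedge e^d,\qquad
\cY_0=\tfrac14\nabla'\psi_{abcd}\wedge\theta^a\wedge\theta^b\otimes e^c\wedge e^d .
\]
Up to a nonzero constant, $\cY_0$ is the double Hodge dual of $\cB$. Since $DF=0$ and $DI=0$, we have $D\cZ=-\iota_I(Z\wedge\cY)$. This proves the first claim and, by \eqref{iota}, the last.

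Next, $D(Z\wedge\cY)=F\cdot(Z\wedge\Psi)$. The contribution of $\cF$ to the right side is $\Omega\,Z\wedge[\Psi\wedge\Psi]$. It vanishes, because the bracket of a Lie algebra valued 2-form with itself is zero. Thus $d^\nabla\cY=O(\cB,\cZ)$. Moreover $d^\nabla\Theta=O(D\cZ,\cZ)=O(\cB,\cZ)$. It follows that $d^\nabla\cY_0=O(\cB,\cZ)$, which is the second claim.
\end{proof}

\subsection{The system in the temporal gauge}
We impose the gauge condition $A(\p_t)=0$. Then $\theta(\p_t)=e_0$, so that $\bar g(\p_t,\p_t)=-1$.

In two-component spinors for $E$, the field $\psi$ is a symmetric spinor of rank four. We add a 2-form $\chi$, that is a symmetric spinor of rank two, and set
\[
\phi_{\alpha|\beta_1\beta_2\beta_3}=\psi_{\alpha\beta_1\beta_2\beta_3}+\varepsilon_{\alpha(\beta_1}\chi_{\beta_2\beta_3)},\qquad
(\Dir_A\phi)^{\dot\alpha}{}_{\beta_1\beta_2\beta_3}=\nabla'^{\alpha\dot\alpha}\phi_{\alpha|\beta_1\beta_2\beta_3}.
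\]
Thus $\phi=(\psi,\chi)$ is a general spinor which is symmetric in its last three indices. It has $16$ real components. To leading order $\Dir_A$ consists of four copies of the Weyl neutrino operator, and for $\chi=0$ it is the spinor form of $\cB$.

Along $\cC$ let $\sigma$ be the reflection of $E$ which sends $N$ to $-N$. It acts on the real tensors $\psi$ and $\chi$. On $\phi$ this action is a complex antilinear involution, so its fixed space has real dimension $8$. We call a tensor \emph{even} or \emph{odd} according to its parity under $\sigma$. The symbol of $\Dir_A$ is equivariant under $\sigma$.

The \emph{reduced system} is
\begin{equation}\label{red}
A(\p_t)=0,\qquad \p_tA=\iota_{\p_t}\cF(A,\psi),\qquad \Dir_A\phi=0,
\end{equation}
with the boundary conditions
\begin{equation}\label{redb}
AN=0\ \text{ on }T\cC,\qquad \sigma\phi=\phi\ \text{ on }\cC .
\end{equation}
The two conditions are linked as follows. Suppose $AN=0$ on $T\cC$. By \eqref{adapt}, the restriction of $\cF N$ to $T\cC$ is formed from the components of $\psi$ with exactly one normal index. These make up the odd part of $\psi$. Hence
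\begin{equation}\label{link}
\sigma\psi=\psi\quad\Longrightarrow\quad \cF(A,\psi)N=0\ \text{ on }T\cC .
\end{equation}
By \eqref{iota}, the converse holds where $\Omega\neq0$.

We treat two domains at once. The first is $\cK=M$, with initial surface $S$ and $t_0=0$. The second, used only for $\lambda>1$, is
\[
\cK=\cK_*=\{1\leq t\leq\tfrac85,\ d_y\leq1-\tfrac32(t-1)\},
\]
with initial surface $S_*$ and $t_0=1$. The lateral boundary of $\cK_*$ is spacelike for small $A$, and it contributes with the favorable sign to all energy estimates. In both cases $\epsilon$ denotes the $C^8$ distance of the data from those of the model.

\begin{lemma}\label{formal}
Admissible data with $\epsilon$ small determine a formal power series $(A,\psi)$ in $t-t_0$, with smooth coefficients, which solves \eqref{conf} and, with $\chi=0$, also \eqref{red}--\eqref{redb}. Its derivatives of order at most $6$ at $t=t_0$ are bounded by $C\epsilon$. The associated metric induces the given data.
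\end{lemma}

\begin{proof}
Let $g$ be as in Definition \ref{adm}. All identities below are understood to infinite order at $t=t_0$. Put $X_0=Z/\Omega$, so that $dX_0$ identifies $\cT_{g_0}$ with the trivial bundle $V$.

Along the initial surface choose an isometry $\ell:(TM,g)\to(TM,g_0)$ which takes $\nu$ to the normal $\nu_0$ of the model. To do so, match the future unit normals, use the positive square root to compare the two spatial metrics, and compose with a Lorentz transformation taking the image of $\nu$ to $\nu_0$, cut off away from the corner. The result depends continuously on the data, and is $C\epsilon$-close to the identity in $C^8$ once the future normals are identified. Extend $\ell$ to an isometry $h:\cT_g\to V$ by $hX=X_0$ and $hI=I$. Then $h(\lambda X-\nu)=N$ on the corner.

For each initial point $x$, solve the following ODE for a curve $c_x(t)$ and an isometry $h$ along it:
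\[
h\ \text{ is }D\text{-parallel along }c_x,\qquad \dot c_x=\mathrm{pr}_{TM}\big(h^{-1}\p_tX_0\big).
\]
Clearly $hI=I$. The vector $w=h^{-1}\p_tX_0$ is orthogonal to $I$ and to $h^{-1}X_0$. So its part in the span of $X$ and $I$ is linear in $\la w,X\ra=\la w,\xi\ra$, where $\xi=X-h^{-1}X_0$. Thus $D_t\xi=\dot c_x-w$ is a homogeneous linear equation for $\xi$, and $hX=X_0$.

For $x$ in the corner, solve the same ODE within $\cC$, projecting to $T\cC$ instead. Since $\lambda X-\nu$ is parallel, $h(\lambda X-\nu)=N$, and so $w$ is orthogonal to $\lambda X-\nu$. The preceding argument again gives $\xi=0$ and $w=\dot c_x$. Hence the two solutions agree, and $c_x$ stays in $\cC$.

Use $(t,x)\mapsto c_x(t)$ as coordinates and $h$ as a trivialization. Then $D=d+A$, with $AI=0$, $A(\p_t)=0$, and $AN=0$ on $T\cC$. By \eqref{iota} the curvature equals $\cF(A,\psi)$, where $\psi$ is the rescaled Weyl tensor of $g$. Lemma \ref{bianchi} gives $\cB=0$, and the converse of \eqref{link} gives $\sigma\psi=\psi$.

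By the Gauss and Codazzi equations, the initial values of $A$ and $\psi$ involve at most two derivatives of the data and of $\ell$. They vanish for the model. Time derivatives are then computed from \eqref{red}. This gives the bound.
\end{proof}

\section{Analysis of the linear system}

Let $\|u(t)\|_j$ be the sum of the $L^2$ norms, on the time slice of $\cK$, of all spacetime derivatives of $u$ of order at most $j$. Put $\tn u_j=\sup_t\|u(t)\|_j$. Then $\tn u_3$ controls the $C^1$ norm.

Fix a small $\eta>0$. Let $\cX$ be the set of smooth $A$ on $\cK$ which have the Taylor series of Lemma \ref{formal} and satisfy
\[
A(\p_t)=0,\qquad AN=0\ \text{ on }T\cC,\qquad \tn A_3\leq\eta .
\]
For small $\epsilon$ this set is not empty. Indeed, Borel's construction respects the linear conditions, the Taylor polynomial of degree three has norm at most $C\epsilon$, and the remaining terms can be made arbitrarily small in $\tn\cdot_3$.

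\begin{proposition}\label{linear}
For $A\in\cX$ there is a unique smooth $\phi=\phi[A]$ on $\cK$ which has the Taylor series of Lemma \ref{formal} and satisfies $\Dir_A\phi=0$, with $\sigma\phi=\phi$ on $\cC$. One has
\begin{equation}\label{low}
\tn{\phi[A]}_3\leq C\epsilon,\qquad \tn{\phi[A_1]-\phi[A_2]}_0\leq C\epsilon\,\tn{A_1-A_2}_0 .
\end{equation}
If $j\geq4$ and $\tn A_{j-1}+\tn\phi_{j-1}+\|\phi(t_0)\|_j\leq R$, then
\begin{equation}\label{high}
\|\phi(t)\|_j\leq C_{j,R}\Big(1+\Big|\int_{t_0}^t\|A(t')\|_j\,dt'\Big|\Big).
\end{equation}
\end{proposition}

\begin{proof}
Consider the vector
\[
J_{\alpha\dot\alpha}[\phi]=\phi_{\alpha|\beta_1\beta_2\beta_3}\,\bar\phi_{\dot\alpha|\dot\beta_1\dot\beta_2\dot\beta_3}\,
e_0^{\beta_1\dot\beta_1}e_0^{\beta_2\dot\beta_2}e_0^{\beta_3\dot\beta_3}.
\]
It is a sum of four neutrino currents. So the Hermitian form $\phi\mapsto\la J[\phi],v\ra$ is definite for timelike $v$ and nondegenerate for spacelike $v$. These forms are the principal symbols of $\Dir_A$ after pairing with $\bar\phi\,e_0e_0e_0$. Hence the system is symmetric hyperbolic.

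By \eqref{adapt}, the boundary form is a nonzero multiple of $\la J[\phi],N\ra$, so $\cC$ is non-characteristic. Since $\sigma$ fixes $e_0$, we have $J[\sigma\phi]=\sigma J[\phi]$. The boundary form therefore vanishes on the fixed space of $\sigma$. This space has half the total dimension, so the boundary condition is maximally dissipative in both time directions. The compatibility conditions hold to all orders by Lemma \ref{formal}.

A linear symmetric hyperbolic system with smooth coefficients, non-characteristic boundary, maximally dissipative boundary conditions and compatible smooth data has a unique smooth solution \cite{RM}. This gives $\phi$ for $\cK=M$. For $\cK=\cK_*$, subtract a function which has the given Taylor series and is even on $\cC$. Extend the resulting source, which is flat at $t=1$, and the coefficients to $[1,\frac85]\times S$, keeping $AN=0$ on $T\cC$. Then solve and restrict.

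For any $u$ which is even on $\cC$ we have the energy estimate
\begin{equation}\label{energy}
\|u(t)\|_0\leq C\Big(\|u(t_0)\|_0+\Big|\int_{t_0}^t\|\Dir_Au\|_0\Big|\Big).
\end{equation}
Differentiate $\phi$ up to $j\geq3$ times along vector fields tangent to $\cC$, using the connection of the model on $E$. These derivatives are even on $\cC$, so \eqref{energy} applies to them. The coefficients of $\Dir_A$ are smooth functions of $A$. By the Sobolev product estimates in three dimensions, the commutators are bounded in $L^2$ by
\[
C\|\phi\|_3\quad\text{if }j=3,\qquad C_{j,R}\big(1+\|\phi\|_j+\|A\|_j\big)\quad\text{if }j\geq4 .
\]
Near $\cC$ the equation can be solved for the normal derivative of $\phi$. By induction on the number of normal derivatives, $\|\phi(t)\|_j$ is bounded by the tangential derivatives just estimated and a multiple of $\|\phi(t)\|_{j-1}$. The constant is uniform for $j=3$, and depends on $R$ for $j\geq4$. Finally $\|\phi(t)\|_{j-1}\leq\|\phi(t_0)\|_{j-1}+C|\int\|\phi\|_j|$. Gronwall's inequality gives the first estimate in \eqref{low}, and also \eqref{high}.

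For the second estimate in \eqref{low}, apply \eqref{energy} with $A=A_1$ to $\phi[A_1]-\phi[A_2]$. The source is $(\Dir_{A_2}-\Dir_{A_1})\phi[A_2]$, which is pointwise at most $C\epsilon|A_1-A_2|$.
\end{proof}

\section{Well-posedness of the conformal IBVP}

\begin{theorem}\label{exist}
For admissible data with $\epsilon$ small there is a smooth solution $(A,\psi)$ of \eqref{conf} on all of $\cK$, with $A(\p_t)=0$ and with the Taylor series of Lemma \ref{formal}. It satisfies $\tn A_3+\tn\psi_3\leq C\epsilon$ and depends continuously on the data in $C^\infty$.
\end{theorem}

\begin{proof}
\emph{Step 1: the reduced system.} Given $A\in\cX$, let $\phi[A]=(\psi,\chi)$. Define $A'$ by its initial value and
\[
A'(\p_t)=0,\qquad \p_tA'=\iota_{\p_t}\cF(A,\psi).
\]
Then $A'I=0$, and $A'$ has the required Taylor series. Since $\psi$ is even on $\cC$ and $\p_t$ is tangent to $\cC$, \eqref{link} shows that $A'N=0$ on $T\cC$. This is what keeps the boundary condition conservative throughout the iteration.

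By \eqref{low},
\[
\tn{A'}_3\leq C\epsilon,\qquad \tn{A_1'-A_2'}_0\leq C\epsilon\,\tn{A_1-A_2}_0 .
\]
For small $\epsilon$ the map $A\mapsto A'$ therefore preserves $\cX$ and is a contraction for $\tn\cdot_0$.

Suppose that the iterates and their fields $\phi$ are uniformly bounded in $\tn\cdot_{j-1}$, where $j\geq4$. By \eqref{high} and the equation for $A'$,
\[
\|A'(t)\|_j\leq C_j\Big(1+\Big|\int_{t_0}^t\|A\|_j\Big|\Big).
\]
For $L$ large this inequality preserves the bound $\|A(t)\|_j\leq Le^{2C_j|t-t_0|}$. So the iterates are bounded in every norm, and they converge in $C^\infty$ to a solution of \eqref{red}--\eqref{redb}.

The same estimates bound all norms of the solution in terms of norms of the data, and show that the solution is Lipschitz in $\tn\cdot_0$ as a function of its initial values. Continuity in $C^\infty$ follows by interpolation.

\emph{Step 2: the constraints.} It remains to prove that $\chi=0$ and $\cZ=0$. Both vanish to infinite order at $t=t_0$. The equation $\Dir_A\phi=0$ says that, up to a nonzero constant,
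\begin{equation}\label{Bchi}
\cB^{\dot\alpha}{}_{\beta_1\beta_2\beta_3}=\nabla'^{\dot\alpha}{}_{(\beta_1}\chi_{\beta_2\beta_3)} .
\end{equation}
By \eqref{red}, $\iota_{\p_t}\cZ=0$, and so $\iota_{\p_t}D\cZ=\p_t\cZ$. Now insert \eqref{Bchi} into Lemma \ref{bianchi}. For a covector $k$,
\[
k^{\beta_1}{}_{\dot\alpha}\,k^{\dot\alpha}{}_{(\beta_1}\chi_{\beta_2\beta_3)}=\pm\tfrac23\la k,k\ra\,\chi_{\beta_2\beta_3}.
\]
We thus obtain
\begin{equation}\label{sub}
\p_t\cZ=O(\nabla\chi,\chi,\cZ),\qquad \nabla'^a\nabla'_a\chi=O(\nabla\chi,\chi,\cZ).
\end{equation}

We next find boundary conditions for $\chi$. By \eqref{adapt}, tangential covariant derivatives commute with $\sigma$. Since $\phi$ is even, the tangential part of $\Dir_A\phi$ is even. The normal part is then even as well, because the sum vanishes. The normal part is the symbol of $\Dir_A$ at $N$ applied to $\nabla'_N\phi$. This symbol is invertible and reverses parity, so $\nabla'_N\phi$ is odd. In particular,
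\[
\chi\ \text{ and }\ \nabla'_0\chi\ \text{ are even},\qquad \nabla'_N\chi\ \text{ is odd}\qquad\text{on }\cC .
\]
Even and odd tensors are orthogonal for the positive definite inner product defined by $e_0$. Multiply the wave equation in \eqref{sub} by $\nabla'_0\chi$ in this inner product, and integrate. The flux through $\cC$ is the product of $\nabla'_0\chi$ with $\nabla'_N\chi$, which is zero. Gronwall's inequality for $\int(|\nabla'\chi|^2+|\chi|^2+|\cZ|^2)$ now gives $\chi=0$ and $\cZ=0$.
\end{proof}

\section{Maximal developments}

Let $(A,\psi)$ be the solution of Theorem \ref{exist}, with $\cK=M$ unless stated otherwise. By Lemmas \ref{metric} and \ref{formal}, $g=\Omega^{-2}\bar g$ solves \eqref{ibvp} on $\cP$ and induces the given data. The estimates of Theorem \ref{stab}(1) follow from Theorem \ref{exist}. The function $\Omega$, and hence $\cP$, is the same as in the model. Note that $\cP\cap\cC=\{|t|<\frac\pi2\}$. We give the arguments for the future only.

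\subsection{Completeness}

\begin{lemma}\label{geod}
Let $c:[0,s_1)\to\cP$ be an affinely parametrized causal geodesic of $g$ or of $g_\cC$, with $s_1<\infty$. Then $(c,\dot c)$ stays in a compact subset of the tangent bundle of $\{\Omega>0\}\subset M$.
\end{lemma}

\begin{proof}
Let $c$ be future-directed, and put $g(\dot c,\dot c)=-\mu^2$ with $\mu\geq0$, and $\cE=-g(\dot c,\p_t)$. Since $\bar g$ is close to $\bar g_0$, the quantities $|\dot c|$, $\dot t$ and $\Omega^2\cE$ are comparable, where $|\cdot|$ is a fixed Riemannian norm on $M$. The reverse Cauchy--Schwarz inequality gives $\cE\geq\mu/\Omega$. The geodesic equation gives
\[
\dot\cE=-\tfrac12(\mathcal L_{\p_t}g)(\dot c,\dot c)=-\tfrac12\Omega^{-2}(\p_t\bar g)(\dot c,\dot c)-\mu^2\Omega^{-1}\p_t\Omega .
\]
This holds also for geodesics of $g_\cC$, because $\p_t$ is tangent to $\cC$. Hence $|\dot\cE|\leq C\cE(\dot t+\mu)$. As $t$ and $s_1$ are bounded, so is $\cE$. Then
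\[
\Big|\frac{d}{ds}\Omega^{-1}\Big|\leq C\Omega^{-2}|\dot c|\leq C\cE
\]
is bounded as well, and so $\Omega$ is bounded below along $c$.
\end{proof}

It follows that $\cP\cap\cC$ is causally geodesically complete. On it $d\tau=dt/\cos t$, so $\Omega=1/\cosh\tau$. By the Gauss equation and \eqref{norm}, $\Ric_{g_\cC}-2g_\cC=\pm W_g(\cdot,\nu,\cdot,\nu)$. This proves Theorem \ref{stab}(2), once we know that $\cD$ contains $\cP\cap\cC$.

\begin{proof}[Proof of Theorem \ref{stab} for $\Lambda\geq0$]
Here $|\lambda|\leq1$ and $\cP=\{|t|<\arccos(-\lambda x^4)\}$. We first show that $S$ is a Cauchy surface of $\cP$.

Let $v$ be a future causal vector at a point of $\cP\cap\{t\geq0\}$, with $dt(v)=1$. Let $I_E$ be the $E$-component of $I$, which corresponds under $dZ$ to the $\bar g_0$-gradient of $\Omega$. Since $DI=0$,
\begin{equation}\label{dOmega}
d\Omega=\la I,DZ\ra=\la I_E,\theta\ra+f\,\Omega .
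\end{equation}
The vector $\theta(v)$ is future causal in $E$, with $e_0$-component $b\in(0,2)$. Hence
\[
v(\Omega)\leq b\,(|\lambda|\sin\varrho-\sin t)+C\Omega .
\]
If $|\lambda|<1$, the bracket is negative where $\Omega=0$, because there $\lambda^2\sin^2\varrho-\sin^2t=\lambda^2-1$. By compactness it is at most $C\Omega$ throughout. If $\lambda=1$, it equals $\Omega\tan\frac{\varrho-t}2\leq\Omega$. In both cases $v(\Omega)\leq C\Omega$.

So $\Omega$ stays bounded below along a past-directed causal curve in $\cP\cap\{t\geq0\}$, and every inextendible such curve reaches $S$. Thus $\cD=\cP$ is a development. By Lemma \ref{geod}, an incomplete causal geodesic has an endpoint in $\cP$. If the geodesic is inextendible, this endpoint lies on $\cC$.

In a proper extension of $\cD$ there would be a timelike geodesic segment which lies in the interior of $\cD$ except for a final point outside $\cD$. We have just excluded this. In particular $\cD$ is maximal.
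\end{proof}

\subsection{The Cauchy horizon}
Now let $\lambda>1$, and put $\scri^\pm=\{\Omega=0,\ \pm t>0\}\subset M$. With the causal sets taken in $(M,\bar g)$, define
\[
\cD=\cP\setminus\big(J^+(\scri^+)\cup J^-(\scri^-)\big).
\]
The removed sets are closed, by the Arzel\`a--Ascoli theorem. A past-directed causal curve starting in $\cD\cap\{t>0\}$ cannot meet $J^+(\scri^+)$, so it stays in $\cD$ until it reaches $S$. Hence $\cD$ is a development. Since $t\geq\frac\pi2$ on $\scri^+$, it contains $\cP\cap\cC$.

\begin{lemma}\label{far}
Suppose $p_n\in\cD$ converge to a point $q\in J^+(\scri^+)$. Then the initial surface is joined to $p_n$ by timelike curves in $\cD$ whose $g$-lengths tend to infinity.
\end{lemma}

\begin{proof}
On $\scri^+$ we have $\la I_E,I_E\ra=\la I,I\ra=\lambda^2-1>0$. By \eqref{dOmega}, $\scri^+$ is a timelike hypersurface for $\bar g$. Its past boundary is $\Sigma_\infty=\{\frac\pi2\}\times\Sigma$. Following a timelike vector field tangent to $\scri^+$ to the past, we find $\scri^+\subset J^+(\Sigma_\infty)$. So $q\in J^+(z)$ for some $z=(\frac\pi2,y')\in\Sigma_\infty$.

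For $t_1<\frac\pi2$, the point $z_1=(t_1,y')$ is in the chronological past of $z$, and hence in that of $q$. The set $I^+(z_1)$ is open. (Both facts hold in the presence of a timelike boundary \cite{AFS}.) So $p_n\in I^+(z_1)$ for large $n$, and the connecting curves lie in $\cD$. The $t$-line from the initial surface to $z_1$ has $g$-length $\int_{t_0}^{t_1}dt/\cos t$, which tends to infinity as $t_1\to\frac\pi2$.
\end{proof}

In a globally hyperbolic spacetime with timelike boundary, the causal curves joining two compact sets have bounded length. Lemma \ref{far} therefore has the following consequence.
\begin{equation}\label{nolimit}
\parbox{0.85\textwidth}{If $p_n\in\cD$ converge in $M$ to a point of $J^+(\scri^+)$, then they have no limit in any globally hyperbolic spacetime which contains $\cD$.}
\end{equation}

\begin{proof}[Proof of Theorem \ref{stab} for $\Lambda<0$ and of Theorem \ref{scc}]
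Suppose that $\cD$ is a proper subset of a development $\cD'$. Join $S$ by a timelike curve to a point of $\cD'\setminus\cD$, say in the future. The initial segment of this curve in $\cD$ has an endpoint in $\cD'\setminus\cD$. As a causal curve in the compact space $M$, it also has an endpoint there, which must lie in $J^+(\scri^+)$. This contradicts \eqref{nolimit}. So $\cD$ is maximal, and the proof of Theorem \ref{stab} is complete.

Every point of $S$ is within distance $\frac\pi2$ of $\Sigma$, and $\bar g$ is $C\epsilon$-close to $\bar g_0$. Hence $J^+(\Sigma_\infty)$ contains $\{t\geq\pi+C\epsilon\}$, and $|t|\leq\pi+C\epsilon<4$ on $\cD$. On the other hand $\Omega\geq\lambda-1>0$ along the whole central line $\varrho=0$. Thus $\cD\neq\cP$, while $g$ is a smooth solution of \eqref{ibvp} on the connected set $\cP$.

The central line is a timelike geodesic of $g_0$. Since $\bar g$ is $C^1$-close to $\bar g_0$, the $g$-geodesics with nearby initial conditions stay close to it and leave $\cD$ in finite proper time. So $\cD$ is timelike incomplete. Finally, by Lemma \ref{geod} every incomplete causal geodesic of $\cD$ converges, with its tangent vector, at a point of $\cP$. If this point is not on $\cC$, the geodesic continues through it.
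\end{proof}

\begin{proof}[Proof of Theorem \ref{patch}]
Apply Theorem \ref{exist} with $\cK=\cK_*$. Let $\cP_*$ be the set where $\Omega>0$ in $\cK_*$, with the lateral and top boundaries of $\cK_*$ removed. Put $\cD_*=\cP_*\setminus J^+(\scri^+\cap\cK_*)$. Past-directed causal curves remain in $\cK_*$ until $t=1$. So, as above, $\cD_*$ is a future development, and Lemma \ref{far} and \eqref{nolimit} hold for it.

Since $\frac85>\frac\pi2$, the timelike hypersurface $\scri^+$ enters the interior of $\cK_*$. Its points there lie in the open set $I^+(\Sigma_\infty\cap\cK_*)$, so $\cD_*\neq\cP_*$. The interior of $\cP_*$ is connected, because $\Omega$ decreases along the $t$-lines. It therefore contains a point $q$ of the frontier of $\cD_*$. Let $B$ be an open ball about $q$ in this interior.

Let $M'$ be a globally hyperbolic solution containing $\cD_*$. Glue $B$ to $M'$ along $B\cap\cD_*$. The result could fail to be Hausdorff only if a sequence in $B\cap\cD_*$ converged both to a point of $B\setminus\cD_*$ and to a point of $M'$. This is excluded by \eqref{nolimit}. We obtain a connected smooth vacuum spacetime which contains $M'$ and the new point $q$.
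\end{proof}

\section{Appendix}

\subsection{Admissible data near the model}
Let $B$ be a small geodesic ball about the center of $(S,\gamma_0)$. Parity in this subsection refers to the point reflection in the center.

\begin{proposition}\label{data}
Let $h_0$ be an even transverse traceless tensor with compact support in $B$. For small $s$ there are admissible data $(\gamma_s,0,0)$ with $\gamma_s=\gamma_0+sh_0+O(s^2)$ in $C^8$. If $h_0\neq0$ and $s\neq0$, their Weyl tensor does not vanish identically.
\end{proposition}

Such $h_0$ form an infinite-dimensional space. Examples are the linearized Cotton--York tensors of odd, compactly supported perturbations of $\gamma_0$.

\begin{proof}
We use the local deformation theorem for scalar curvature \cite{Cor,CD}. Let $R'$ be the linearized scalar curvature at $\gamma_0$, let $\mathcal N$ be the kernel of its adjoint on $B$, and let $\zeta\geq0$ be a radial bump function in $B$. Suppose $\tilde\gamma$ is smooth and close to $\gamma_0$ in $C^k$, for a fixed large $k$, and $R_{\tilde\gamma}-2\Lambda$ is supported in a fixed compact subset of $B$. The theorem gives a smooth $h$, supported in $\bar B$, with
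\[
R_{\tilde\gamma+h}-2\Lambda\in\zeta\mathcal N,\qquad \|h\|_{C^8}\leq C\|R_{\tilde\gamma}-2\Lambda\|_{C^k}.
\]
The tensor $h$ depends continuously on $\tilde\gamma$, and is even if $\tilde\gamma$ is. The even part of $\mathcal N$ is spanned by the radial static potential $V_0$, normalized to equal $1$ at the center.

For small $m$ let $\gamma^m=d\rho^2+r(\rho)^2g_{S^2}$ be the spatial Schwarzschild--(anti-)de Sitter metric, with $(r')^2=1-2m/r-\Lambda r^2/3$. We define it outside a smaller ball and slightly beyond $\Sigma$, smoothly in $m$, with $\gamma^0=\gamma_0$. Take
\[
\tilde\gamma=\gamma_0+sh_0+\zeta_1(\gamma^m-\gamma_0),
\]
where the radial cutoff $\zeta_1$ vanishes on the smaller ball and equals $1$ near $\p B$ and outside $B$. Since $R'h_0=0$, the correction $h$ is $O(s^2+|m|)$, and $R_{\tilde\gamma+h}-2\Lambda=a\zeta V_0$ for a constant $a=a(s,m)$. Multiply by $V_0$ and integrate over $B$. The linear term reduces to the mass flux through $\p B$, and so
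\[
a\int_B\zeta V_0^2=16\pi m+O(s^2+m^2).
\]
By the intermediate value theorem, $a=0$ for some $m=O(s^2)$.

In the model, $r'/r$ equals $\lambda$ on $\Sigma$ and has derivative $-1$ there. So $\gamma^m$ has a nearby sphere with $r'/r=\lambda$. Let $\gamma_s$ be the metric on the ball bounded by this sphere, pulled back to $S$ by a radial diffeomorphism which is $O(m)$-close to the identity.

The vacuum Cauchy development of a slightly larger ball is spherically symmetric near this sphere. Let $\cC$ be swept out by the radial curves which start orthogonally to $S$ and have constant outward acceleration $\lambda$. Its principal curvatures are $\lambda,k,k$, and the Codazzi equation reads $\frac d{d\tau}\big(r(k-\lambda)\big)=0$. Since $k=\lambda$ initially, $\cC$ is umbilic. Hence the data are admissible.

For time-symmetric data, the electric part of the Weyl tensor is the trace-free Ricci tensor of $\gamma_s$. Its linearization at $h_0$ is $-\frac12\Delta h_0$ plus a multiple of $h_0$. By unique continuation this is nonzero when $h_0\neq0$ has compact support.
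\end{proof}

\subsection{Schwarzschild--anti-de Sitter}
Let $\lambda>1$ and $m>0$, and consider
\[
g=-U\,dT^2+U^{-1}dr^2+r^2g_{S^2},\qquad U=1-\frac{2m}r+(\lambda^2-1)r^2 .
\]
A spherically symmetric boundary with $K_\cC=\lambda g_\cC$ satisfies $\dot r^2=\lambda^2r^2-U=r^2-1+2m/r$, in proper time. Take a solution with $r\to\infty$, and the region inside it.

At a boundary point where $r=R$, put $r=R\rho$, and multiply $T$ and normal coordinates on $S^2$, centered at this point, by $R$. As $R\to\infty$ the metric and the boundary converge smoothly, on compact subsets of $\{\rho>0\}$, to
\[
-(\lambda^2-1)\rho^2dT^2+\frac{d\rho^2}{(\lambda^2-1)\rho^2}+\rho^2|dw|^2,\qquad w\in\bR^2,
\]
with boundary given by $\dot\rho=\rho$. This is the model in the Poincar\'e chart with $\rho=(\sin t+x\cdot y)/\Omega$. That chart contains $S_*$, on which $\sin t+x\cdot y>0$ and $\Omega>0$.

So at late times the spacetime contains patches which are arbitrarily $C^8$-close to the model data on $S_*$. Theorem \ref{patch} applies to every admissible perturbation of the data on a Cauchy surface through such a patch, provided only that the perturbation is small on the patch.

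\end{document}
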